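\documentclass[11pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb}
\usepackage[hidelinks]{hyperref}
\newtheorem{thm}{Theorem}[section]
\newtheorem{defn}[thm]{Definition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{rmk}[thm]{Remark}
\newtheorem{fact}[thm]{Fact}
\newtheorem{question}[thm]{Question}
\newtheorem{main}{Theorem}
\renewcommand{\themain}{\Alph{main}}
\newcommand{\cstar}{$\mathrm{C}^*$}
\newcommand{\R}{\mathcal R}
\newcommand{\N}{\mathbb N}
\newcommand{\F}{\mathbb F}
\newcommand{\E}{\mathbb E}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\cX}{\mathcal X}
\newcommand{\cB}{\mathcal B}
\newcommand{\e}{\epsilon}
\newcommand{\dd}{\mathbf d}
\newcommand{\zo}{\mathbf 0^{(\omega)}}
\DeclareMathOperator{\Th}{Th}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\Eq}{Eq}
\DeclareMathOperator{\Dom}{Dom}
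\DeclareMathOperator{\Adm}{Adm}
\DeclareMathOperator{\loss}{loss}
\DeclareMathOperator{\Loss}{Loss}
\DeclareMathOperator{\out}{out}
\DeclareMathOperator{\spec}{spec}

\title{Operator algebras whose theories compute arithmetic}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that the theory of every computably presented II$_1$ factor is Turing equivalent to true first-order arithmetic. This applies to the hyperfinite II$_1$ factor $\R$ and to $L(\Gamma)$ for every ICC group $\Gamma$ with solvable word problem. We also prove two conjectures of Goldbring and Hart: the theory of any existentially closed (e.c.) II$_1$ factor, or e.c. embeddable factor, computes first-order arithmetic, and the theories of infinitely generic II$_1$ factors and \cstar-algebras compute second-order arithmetic. Consequently, there are continuum many theories of e.c. II$_1$ factors, of e.c. embeddable factors, and of e.c. \cstar-algebras. Moreover, $\R$ is not infinitely generic, and its theory has no axiomatization of bounded quantifier complexity.
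\end{abstract}

\maketitle

\section{Introduction}

Once a structure is known to be undecidable, one would like to locate its theory among the Turing degrees. For many operator algebras, Goldbring and Hart \cite{GH} gave an upper bound, namely the degree $\zo$ of true first-order arithmetic. Their examples include the hyperfinite II$_1$ factor $\R$, as well as $L(\Gamma)$ and $C^*_\lambda(\Gamma)$ for $\Gamma$ finitely generated with solvable word problem. The lower bounds that we are aware of concern universal theories. In particular, that of $\R$ has degree $\mathbf 0'$ \cite{GH2}, by $\mathrm{MIP}^*=\mathrm{RE}$ \cite{MIP}, and that of a locally universal factor is not computable \cite{AM}.

In this paper, we raise the lower bound to $\zo$. Call a tracial von Neumann algebra \emph{embeddable} if it embeds into an ultrapower of $\R$. Call a Turing degree \emph{PA} if it computes a completion of Peano arithmetic; the degree $\mathbf 0$ is not PA.

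\begin{main}\label{A}
Let $M$ be a II$_1$ factor satisfying one of the following:
\begin{enumerate}
\item $M$ has a $\dd$-computable presentation, where $\dd$ is not PA;
\item $M$ is existentially closed (e.c.);
\item $M$ is e.c. in the class of embeddable algebras.
\end{enumerate}
Then $\zo\leq_T\Th(M)$.
\end{main}

Parts (2) and (3) prove the second conjecture in \cite[Section 5]{GH}, and the restriction on $\dd$ in (1) is optimal (Remark \ref{sharp}). It follows that each of the following has degree \emph{exactly} $\zo$:
\begin{enumerate}
\item $\Th(\R)$, and the theory of any other computably presented II$_1$ factor;
\item $\Th(L(\Gamma))$ for $\Gamma$ a countable ICC group with solvable word problem;
\item $\Th(C^*_\lambda(\Gamma))$ for $\Gamma$ a finitely generated Powers group with solvable word problem, such as a nonabelian free group of finite rank;
\item the finite forcing companion of the theory of II$_1$ factors.
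\end{enumerate}
It also follows that $\Th(\R)$ is not $\forall_n$-axiomatizable for any $n$. The case $n=2$ answers \cite[Question 2.5]{FGHS}.

Our second theorem proves the first conjecture in \cite[Section 5]{GH}, together with its embeddable variant.

\begin{main}\label{B}
In each of the following classes, the theory of the infinitely generic algebras is Turing equivalent to true second-order arithmetic: tracial von Neumann algebras, embeddable tracial von Neumann algebras, and unital \cstar-algebras. In each class, the e.c. algebras have continuum many different theories.
\end{main}

Whether there are even two such theories was left open in \cite{GH,GH3}. Comparing degrees, we also see that $\R$ is not an infinitely generic embeddable factor.

The proofs for II$_1$ factors have two steps. In Section 3, we show that a fixed list of formulae defines arbitrarily large finite sets, and all relations on them, in every II$_1$ factor. By compactness, the same formulae sometimes define infinite sets. The second step is to find axioms excluding this in the factors of interest. We use a Tennenbaum-style argument for (1), amalgamated free products for (2), and $\mathrm{MIP}^*=\mathrm{RE}$ for (3). That theorem is needed only for (3) and for the embeddable case of Theorem \ref{B}. For \cstar-algebras we give a separate argument in Section 6.

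Several ideas are borrowed. The overall plan for e.c. factors is modelled on the definability of the standard numbers in e.c. models of arithmetic \cite{HW}. Farah, Jekel, and Pi \cite{FJP} used quantum expanders to refute model completeness for a large class of II$_1$ factors. Closest to Section 3 is the work of Alekseev and Thom \cite{AT}, who, building on \cite{ALT}, uniformly define the internal subalgebras of matrix ultraproducts and recover permutation groups from them. We do not use those results. Lemma \ref{select} adapts the linearity and long code tests of \cite{BLR,BGS}. Recognizing matrix algebras through approximate Pauli relations is familiar from self-testing \cite{NV}. In Section 6 we separate expanders by tensor norms, as in \cite{JP}.

We assume familiarity with continuous logic and follow \cite{GH} for presentations and for the computability of theories.

\section{Preliminaries}

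\subsection{Interpreting arithmetic in continuous logic}

We put $\N=\{1,2,\ldots\}$. All algebras and inclusions are unital. A \textbf{symmetry} is a self-adjoint unitary. For tuples, $\|y\|_2=(\sum_i\|y_i\|_2^2)^{1/2}$, and $[x,y]$ is the tuple of all commutators $[x_i,y_j]$. Distances in tracial algebras refer to $\|\cdot\|_2$. A symmetry (resp. unitary) within $\e$ of a von Neumann subalgebra is within $2\e$ of a symmetry (resp. unitary) of that subalgebra.

All our formulae are Lipschitz and use computable connectives. We let variables range over unitaries, symmetries, self-adjoint contractions or isometries. This is harmless: the distance to each of these sets is bounded by an explicit quantifier-free formula vanishing on it, a multiple of which can be added as a penalty. Constants denoted by $C$ or hidden in $O(\cdot)$ depend only on the finitely many formulae under discussion. They never depend on the algebra or the parameters. To \textbf{round} a formula is to compose it with a continuous piecewise linear function that equals $0$ on one side of a given interval and $1$ on the other.

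Consider $[0,1]$-valued formulae $\nu(a)$, $\Eq$, $\operatorname{Add}$, $\operatorname{Mul}$, possibly with a parameter $p$, and a classical structure $\mathfrak N$ with two ternary relations. The formulae \textbf{interpret} $\mathfrak N$ in $M$ if there is a map $a\mapsto|a|$ from $\{\nu<1\}$ to $\mathfrak N$ such that:
\begin{itemize}
\item $\{\nu=0\}$ is mapped onto $\mathfrak N$;
\item on $\{\nu<1\}$, the other three formulae take the value $0$ or $1$ according as equality, or the corresponding relation, holds or fails.
\end{itemize}
A further $[0,1]$-valued formula $m(a,c)$ \textbf{codes all sets} if for every $S\subseteq\mathfrak N$ there is $c$ such that, on $\{\nu<1\}$, we have $m(a,c)=0$ for $|a|\in S$ and $m(a,c)=1$ for $|a|\notin S$.

\begin{lemma}\label{translate}
From these formulae and a first-order sentence $\theta$, one can compute a $[0,1]$-valued formula $\sigma_\theta(p)$ with the following property. Whenever the formulae interpret $\mathfrak N$, its value is $0$ if $\mathfrak N\models\theta$ and $1$ otherwise. If $m$ codes all sets, the same holds for monadic second-order $\theta$.
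\end{lemma}

\begin{proof}
Translate negation by $1-\varphi$, conjunction by $\max$, and an existential quantifier by $\inf_a\min(1,\varphi+10\nu(a))$. By induction, the values are correct on $\{\nu<1/10\}$.

For set variables, let $\operatorname{set}(c)$ be the supremum over $a,a'$ of the positive part of
\[
\max\bigl(\min(m(a,c),1-m(a,c)),\ |m(a,c)-m(a',c)|-\Eq(a,a')\bigr)-\nu(a)-\nu(a').
\]
Every subset has a code with $\operatorname{set}(c)=0$. If $\operatorname{set}(c)<1/10$, then on $\{\nu<1/10\}$ the value $m(a,c)$ is below $3/10$ or above $7/10$, and which of these occurs depends only on $|a|$. Translate membership by rounding $m$, and set quantifiers using the penalty $10\operatorname{set}(c)$.
\end{proof}

\subsection{A Kazhdan group}

Let $\Lambda=\mathrm{EL}_3(\F_2\langle\xi,\zeta\rangle)$. It is generated by the involutions $s_1,\ldots,s_{18}$ given by the elementary matrices with off-diagonal entry $1$, $\xi$ or $\zeta$, and it has property (T) \cite{EJ}. Fix a rational $\kappa\in(0,1)$ such that $\frac1{18}\sum_i\pi(s_i)\leq1-\kappa$ in every unitary representation without invariant vectors. Then, in any unitary representation on a Hilbert space $H$,
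\begin{equation}\label{T}
2\kappa\dist(v,H^\Lambda)^2\leq\max_i\|\pi(s_i)v-v\|^2\qquad(v\in H).
\end{equation}

Send $\xi$ to the nilpotent shift in $M_n(\F_2)$ and $\zeta$ to its transpose, so that $1-\xi\zeta\mapsto E_{11}$ and $1-\zeta\xi\mapsto E_{nn}$. This ring homomorphism is onto, so $\Lambda$ maps onto the simple group $\mathrm{SL}_{3n}(\F_2)$. Hence $\Lambda$ acts $2$-transitively on
\[
\Omega_n:=\F_2^{3n}\setminus\{0\}.
\]
The element $(1-\zeta\xi)\xi^{n-1}(1-\xi\zeta)$ has nonzero image in $M_l(\F_2)$ exactly when $l=n$. By simplicity:
\begin{equation}\label{indep}
\text{the kernel of the action of $\Lambda$ on $\textstyle\bigsqcup_{l\neq n}\Omega_l$ is transitive on $\Omega_n$.}
\end{equation}

By a \textbf{matrix algebra} we mean a copy of $M_{2^n}(\mathbb C)=B(\ell^2(\F_2^n))$. It has the orthonormal basis $(Z_vX_u)_{u,v\in\F_2^n}$, where $Z_v$ is multiplication by $\omega\mapsto(-1)^{v\cdot\omega}$ and $X_u$ is translation by $u$. We write $e_1,\ldots,e_n$ for the standard basis of $\F_2^n$. If $N=M_{8^n}(\mathbb C)$, we view the $s_i$ as permutation matrices in $N$ and put
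\[
g_N:=(s_1,\ldots,s_{18},Z_{e_1},X_{e_1}).
\]
This tuple is a quantum expander, of the kind considered in \cite{GE}.

\begin{lemma}\label{gap}
Let $N=M_{8^n}(\mathbb C)$ be contained in a II$_1$ factor $M$, and let $A\subseteq N$ be the diagonal. For $w\in M$ and unitaries $t_i\in N'\cap M$,
\begin{align*}
\dist(w,A'\cap M)&\leq C\Bigl(\|[w,Z_{e_1}]\|_2+\sum_i\|[w,s_it_i]\|_2\Bigr),\\
\dist(w,N'\cap M)&\leq C\|[w,g_N]\|_2.
\end{align*}
\end{lemma}

\begin{proof}
Let $\e$ be the quantity in parentheses. Write $w=\sum_uw_u$ with $Z_vw_uZ_v=(-1)^{u\cdot v}w_u$, and put $f(u)=\|w_u\|_2$ for $u\in\Omega_n$. Conjugation by $s_it_i$ permutes these eigenspaces as $s_i$ does, so $\|f\circ s_i-f\|_{\ell^2}\leq\e$. By \eqref{T}, $f$ is within $O(\e)$ of a constant. The set $\{u:u_1=1\}$ is at least half of $\Omega_n$, and $4\sum_{u_1=1}f(u)^2=\|[w,Z_{e_1}]\|_2^2$. Hence $\|f\|_{\ell^2}=O(\e)$, which is the first inequality.

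The same argument, using the dual action, applies to the algebra spanned by the $X_u$. The conditional expectations onto the two commutants commute and have product $E_{N'\cap M}$, which gives the second inequality.
\end{proof}

\subsection{Stability}

Part (1) below is a form of the Gowers--Hatami theorem \cite{GoH,DOT}. We include the proof because we need to remain inside $M$.

\begin{lemma}\label{stable}
Let $G$ be a finite group and $M$ a II$_1$ factor.
\begin{enumerate}
\item If $f:G\to U(M)$ satisfies $\E_{g,h}\|f(gh)-f(g)f(h)\|_2^2\leq\e^2$, there is a homomorphism $\rho:G\to U(M)$ with $\E_g\|f(g)-\rho(g)\|_2^2\leq C\e^2$.
\item Suppose that homomorphisms $\rho,\rho':G\to U(M)$ have the same character, and that $s\in U(M)$ satisfies $\|s\rho(g)s^*-\rho'(g)\|_2\leq\e$ for all $g$. Then some unitary within $2\e$ of $s$ conjugates $\rho$ to $\rho'$.
\end{enumerate}
\end{lemma}

\begin{proof}
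(1) Give $M\otimes B(\ell^2G)$ the trace $\Tr$ with $\Tr(1)=|G|$. Let $V$ be the column isometry $|G|^{-1/2}(f(g))_g$ and $\lambda$ the right regular representation. The hypothesis says that $\E_h\|\lambda(h)V-Vf(h)\|_2^2\leq\e^2$. Averaging shows that $q=VV^*$ is within $2\e$ of $\lambda(G)'$, hence within $4\e$ of a projection in $\lambda(G)'$. The trace of that projection is within $16\e^2$ of $1$. As $\lambda(G)'$ is diffuse, it contains a projection $p$ with $\Tr(p)=1$ and $\|p-q\|_2\leq8\e$. Extend the polar part of $pV$ to a column isometry $V'$ with range $p$. Then $\|V'-V\|_2=O(\e)$, and $\rho(h)=V'^*\lambda(h)V'$ works.

(2) The contraction $k=\E_g\rho'(g)^*s\rho(g)$ is an intertwiner within $\e$ of $s$. As the characters agree, there is a unitary intertwiner $u$. Polar decomposition of $u^*k$ in the finite algebra $\rho(G)'\cap M$ gives $k=s'|k|$ with $s'$ a unitary intertwiner. This is a nearest unitary to $k$, so $\|s'-k\|_2\leq\e$.
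\end{proof}

\section{Finite sets in II$_1$ factors}

\subsection{Selecting from a list}

Let $Q=M_{2^m}(\mathbb C)$, and let $y^1,\ldots,y^m$ be commuting symmetries that commute with $Q$. Their \textbf{control} is the symmetry
\[
W=\prod_{j=1}^m\Bigl(\frac{1+X_{e_j}}2+\frac{1-X_{e_j}}2\,y^j\Bigr).
\]
Conjugation by $Z_{e_j}$ multiplies the $j$th factor by $y^j$ and fixes the others. Thus, if $(p_v)$ is a partition of unity by projections commuting with $Q$ and the $y^j$, then
\begin{equation}\label{control}
x=\sum_vZ_vp_v\quad\Longrightarrow\quad xWxW=\sum_v\Bigl(\prod_{j:\,v_j=1}y^j\Bigr)p_v.
\end{equation}

A nonempty list $y^1,\ldots,y^m$ of $k$-tuples of symmetries in a matrix algebra $N_0$ is \textbf{admissible} if $[y^j_i,y^l_i]=0$ for all $i,j,l$. By repeating entries, we always assume that $3$ divides $m$.

\begin{lemma}\label{select}
For each $k$ there are tuples of polynomials $S(x,c)$ and $T(x,c)$ with the following property. For any admissible list in $N_0$, there are a matrix algebra $N\supseteq N_0$, a copy $Q\subseteq N_0'\cap N$ of $M_{2^m}(\mathbb C)$, and a tuple $c$ of symmetries in $N$ containing $g_Q$ and $g_N$, such that the following hold in every II$_1$ factor $M\supseteq N$. Put $x_j=Z_{e_j}\in Q$.
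\begin{enumerate}
\item If $x=\sum_jx_jp_j$ for a partition of unity $(p_j)$ in $N'\cap M$, then $S(x,c)=0$ and $T(x,c)=\sum_jy^jp_j$. We call such an $x$ a \textbf{mixture}.
\item Every symmetry $x\in M$ is within $C\|S(x,c)\|_2$ of a mixture.
\end{enumerate}
If the list consists of rational matrices, then so does $c$, and $c$ can be computed from the list.
\end{lemma}

\begin{proof}
Enlarge $N_0$ to a matrix algebra $N_1$ whose size is a power of $8$ and which contains $2m$ independent diagonal symmetries $r_j,r'_j$ of trace zero. Let $N=N_1\otimes Q\otimes Q_1$, where $Q_1$ is a second copy of $Q$, and put $P=N'\cap M$. Let $F,F_1,F_2\in Q\otimes Q_1$ be the permutation matrices sending $(\omega,\omega')$ to
\[
(\omega',\omega),\qquad(\omega,\omega+\omega'),\qquad(\omega+\omega',\omega')
\]
respectively. Put $T_i=xW_ixW_i$, where $W_i$ is the control of $(y^j_i)_j$. Define $U_0,\ldots,U_3$ in the same way from the families $(-1)_j$, $(r_j)_j$, $(r'_j)_j$ and $(\max(r_j,r'_j))_j$. Let $c$ consist of all these controls, $F,F_1,F_2$, and $g_{N_1},g_Q,g_{Q_1},g_N$. Let $S$ consist of
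\begin{gather*}
[x,g_{N_1}],\qquad[x,g_{Q_1}],\qquad[x,F_1],\qquad F_2xF_2-xFxF,\\
U_0+1,\qquad 2U_3-(1+U_1+U_2-U_1U_2).
\end{gather*}
Since $2\max(r,r')=1+r+r'-rr'$ for signs $r,r'$, part (1) follows from \eqref{control}.

For (2), put $\e=\|S(x,c)\|_2$. We move $x$ four times, each time by $O(\e)$. First, by Lemma \ref{gap} we may assume that $x\in Q\otimes P$. For such $x$, $\|[x,F_1]\|_2$ is $\sqrt2$ times the norm of the off-diagonal part of $x$. So we may assume that $x$ is diagonal, that is, a function $f$ from $\F_2^m$ to the symmetries of $P$. The fourth entry of $S$ now gives
\[
\E_{\omega,\omega'}\|f(\omega+\omega')-f(\omega)f(\omega')\|_2^2=O(\e^2).
\]
By Lemma \ref{stable}(1) we may assume that $f$ is a homomorphism, that is, $x=\sum_vZ_vp_v$ for a partition of unity $(p_v)$ in $P$.

By \eqref{control}, the fifth entry gives $\tau(p_0)=O(\e^2)$. Write $r_j=(-1)^{a_j}$ and $r_j'=(-1)^{b_j}$. Under $p_v$, the last entry has absolute value $4$ wherever $\sum_{j\neq l}v_jv_la_jb_l=1$ in $\F_2$. If $v$ has weight at least two, this is a nonzero bilinear form in $(a,b)$, so it equals $1$ with probability at least $1/4$. Hence the $p_v$ with $v$ not of weight one have total trace $O(\e^2)$. Adding them to $p_{e_1}$ produces a mixture.
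\end{proof}

\begin{prop}\label{distance}
For each $k$ there is a nonnegative formula $D_k(y,c)$, $1$-Lipschitz in $y$, with the following property. For every admissible list $\mathcal F$ in a II$_1$ factor $M$, there is $c$ in $M$ with $D_k(\cdot,c)=\dist(\cdot,\mathcal F)$.
\end{prop}

\begin{proof}
The inclusion $N_0\subseteq M$ extends to the algebra $N$ of Lemma \ref{select}. With $C$ as in Lemma \ref{gap}, put
\[
\beta(x,c)=\sup_{v\in U(M)}\bigl(\|[v,x]\|_2-2C\|[v,g_N]\|_2\bigr).
\]
Then $\beta\geq0$ and $\beta(x_j,c)=0$. Averaging over $v\in U(N'\cap M)$ gives $\dist(x,N)\leq\beta(x,c)$. For a mixture,
\[
\dist(x,N)^2=1-\sum_j\tau(p_j)^2\geq1-\max_j\tau(p_j)=\tfrac12\min_j\|x-x_j\|_2^2.
\]
So every symmetry $x$ is within $O(\|S(x,c)\|_2+\beta(x,c))$ of some $x_j$. For a large enough constant $C'$ we may therefore take
\[
D_k(y,c)=\inf_x\bigl(\|y-T(x,c)\|_2+C'\|S(x,c)\|_2+C'\beta(x,c)\bigr).\qedhere
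\]
\end{proof}

\subsection{Frames}

We need to quantify over the parameters $c$, and so must understand parameters which only approximately behave as intended. An \textbf{axiom} is an equation $\varphi=0$, with $\varphi$ a nonnegative formula. It holds \textbf{up to $\delta$} if $\varphi<\delta$. We state axioms in words: ``and'' is $\max$, ``or'' is $\min$, an equation is the norm of a difference, and an inequality is the positive part of a difference. Throughout, $\delta$ is sufficiently small.

Write $d(x)=D_1(x,c)$, with variables ranging over symmetries. The \textbf{set axioms} for $c$ are:
\begin{itemize}
\item for every $x$ there is $y$ with $d(y)=0$ and $\|x-y\|_2\leq d(x)$;
\item for all $x,y$, $\ \min(\|x-y\|_2,1-\|x-y\|_2)\leq d(x)+d(y)$.
\end{itemize}
They hold if $d$ is the distance to a finite $1$-separated set. Suppose that they hold up to $\delta$. Then two points of $\{d<\delta\}$ are at distance less than $3\delta$ or more than $1-3\delta$. A maximal $\frac12$-separated subset $\mathcal F$ of $\{d<\delta\}$ is therefore nonempty and satisfies $|d-\dist(\cdot,\mathcal F)|\leq4\delta$. We fix such an $\mathcal F$ and call it the set \textbf{coded} by $c$. If $\varphi$ is $L$-Lipschitz, then $\inf_x(\varphi(x)+Ld(x))$ is within $4L\delta$ of $\inf_{\mathcal F}\varphi$. Thus we may quantify over coded sets, with error $O(\delta)$ in general and no error when $d=\dist(\cdot,\mathcal F)$.

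\begin{defn}
A \textbf{$\delta$-frame} is a triple of parameters, coding sets $\cZ,\cX,\cB$, which satisfies up to $\delta$ the set axioms and the following:
\begin{enumerate}
\item $\cZ$ and $\cX$ are closed under multiplication, and $\cB\subseteq\cZ$;
\item any $z\in\cZ$ and $x\in\cX$ commute or anticommute;
\item every $z\in\cZ$ equals $1$ or anticommutes with some $x\in\cX$, and likewise with $\cZ$ and $\cX$ interchanged;
\item for every $b\in\cB$ there is $x\in\cX$ anticommuting with $b$, such that every $b'\in\cB$ equals $b$ or commutes with $x$.
\end{enumerate}
\end{defn}

Let $l\geq n$ be a multiple of $6$. By Proposition \ref{distance}, the sets $\{Z_v\}$, $\{X_u\}$ and $\{Z_{e_1},\ldots,Z_{e_n}\}$ in $M_{2^l}(\mathbb C)\subseteq M$ have codes satisfying these axioms exactly. We call this a \textbf{standard frame}.

In any $\delta$-frame, the product of two elements of $\cZ$ is within $O(\delta)$ of a unique element of $\cZ$. Since $\cZ$ is separated, this operation makes it a group of exponent two, that is, an $\F_2$-vector space. The same holds for $\cX$. The commutation signs give a nondegenerate bilinear pairing between $\cZ$ and $\cX$, and $\cB$ is identified with a linearly independent subset of $\cZ$.

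A \textbf{Rademacher family} is a finite family of commuting symmetries all of whose nonempty products have trace zero. In a II$_1$ factor, any two such families with the same index set are unitarily conjugate.

\begin{lemma}\label{pauli}
In a $\delta$-frame, any finite subsets of $\cZ$ and $\cX$ lie in subspaces $\{z_v:v\in\F_2^n\}$ and $\{x_u:u\in\F_2^n\}$, with pairing $u\cdot v$, for which some copy of $M_{2^n}(\mathbb C)$ in $M$ satisfies
\[
\|z_v-Z_v\|_2+\|x_u-X_u\|_2=O(\delta)\qquad\text{for all }u,v.
\]
In particular, any finite subset of $\cB$ is termwise within $O(\delta)$ of a Rademacher family.
\end{lemma}

\begin{proof}
By linear algebra, the subsets lie in finite subspaces on which the pairing is nondegenerate; choose dual bases. The map $f(\pm Z_vX_u)=\pm z_vx_u$ on the abstract Pauli group is multiplicative up to $O(\delta)$ at every pair. Take $\rho$ from Lemma \ref{stable}(1). Comparing $f(gh)f(h)^*$ with $\rho(gh)\rho(h)^*$ and averaging over $h$, we get $\|f(g)-\rho(g)\|_2=O(\delta)$ for every $g$. In particular, $p=(1+\rho(-1))/2$ has trace $O(\delta^2)$. If $p\neq0$, replace $\rho$ under $p$ by a copy of the defining representation in $pMp$. Now $\rho(-1)=-1$, so $\rho$ extends to $M_{2^n}(\mathbb C)$.
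\end{proof}

\subsection{Relations and arithmetic}\label{relations}

Suppose that $\cB_1,\ldots,\cB_k$ come from $\delta$-frames. For a parameter $r=(u_1,\ldots,u_k,c)$ with the $u_i$ unitary, let $R(b_1,\ldots,b_k;r)$ be
\[
D_k\bigl((u_1b_1u_1^*,\ldots,u_kb_ku_k^*),c\bigr),
\]
rounded to be $0$ below $1/4$ and $1$ above $1/2$. The \textbf{relation axiom} for $r$ says that $R$ takes only the values $0$ and $1$ on $\prod_i\cB_i$. If it holds up to a small $\e$, we say that $r$ codes the relation $\{R<1/2\}$. Any fixed first-order formula $\psi$ in coded relations and equality then gives a continuous formula $\langle\psi\rangle$, whose value is within $O(\delta+\e)$ of $0$ if $\psi$ is true, and of $1$ if it is false.

\emph{If the $\cB_i$ are finite, every relation on $\prod_i\cB_i$ has a code for which $R$ is exactly $\{0,1\}$-valued on $\prod_i\cB_i$.} Indeed, by Lemma \ref{pauli} we can choose $u_i$ moving each $\cB_i$ to within $O(\delta)$ of a subfamily of one Rademacher family in a matrix algebra. Now apply Proposition \ref{distance} to the image of the relation, together with the tuple $(-1,\ldots,-1)$.

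\begin{defn}
A \textbf{finiteness test} for a class $\mathcal K$ of II$_1$ factors is a finite list of axioms, extending the frame axioms and possibly involving more parameters, such that for some $\delta>0$ and every $M\in\mathcal K$:
\begin{enumerate}
\item for every $n\in\N$, the axioms have an exact solution in $M$ with $|\cB|=n$;
\item whenever the axioms hold in $M$ up to $\delta$, the set $\cB$ is finite.
\end{enumerate}
\end{defn}

\begin{prop}\label{arith}
If $\mathcal K$ has a finiteness test, then a single list of formulae interprets $(\N,+,\cdot)$ without parameters in every $M\in\mathcal K$. Consequently, $\zo\leq_T\Th(M)$.
\end{prop}

\begin{proof}
Let $\nu(a)$ be the maximum of the axioms divided by $\delta$, truncated at $1$. If $\nu(a)<1$, put $|a|=|\cB|$.

Let $\psi$ say that a ternary relation is the graph of a bijection $\cB_1\times\cB_2\to\cB_3$. Let $\alpha(a_1,a_2,a_3)$ be the infimum over $r$ of the maximum of $\langle\psi\rangle$ and the relation axiom. There is $\e_0>0$, independent of all small $\delta$, such that $\alpha<\e_0$ implies $|a_1||a_2|=|a_3|$. Conversely, this equation implies $\alpha=O(\delta)$. Decrease $\delta$ until this bound is below $\e_0/2$, and round $\alpha$ to get $\operatorname{Mul}$. Bijections $\cB_1\sqcup\cB_2\to\cB_3$ and $\cB_1\to\cB_2$ give $\operatorname{Add}$ and $\Eq$ in the same way. Now apply Lemma \ref{translate}.
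\end{proof}

\section{Factors with computable presentations}

\subsection{Coding sets of integers}

For a tuple $c=(c_1,\ldots,c_{18})$ of unitaries in a II$_1$ factor $M$ and $n\in\N$, put
\[
\ell_n(c)=\inf_{(r_\omega)}\max_{i,\omega}\|c_ir_\omega c_i^*-r_{s_i\omega}\|_2,
\]
where $(r_\omega)$ ranges over the Rademacher families in $M$ indexed by $\Omega_n$. For $S\subseteq\N$, let $G_S$ be the subgroup of $\prod_{n\in S}(\F_2^{\Omega_n}\rtimes\operatorname{Sym}(\Omega_n))$ generated by $\bigoplus_{n\in S}\F_2^{\Omega_n}$ and the image of $\Lambda$. This group is countable and residually finite, and it is finite when $S$ is. Let $c_S$ be the image of $(s_1,\ldots,s_{18})$ in $L(G_S)$.

\begin{lemma}\label{code}
In any II$_1$ factor $M\supseteq L(G_S)$, we have $\ell_n(c_S)=0$ for $n\in S$ and $\ell_n(c_S)\geq\kappa$ for $n\notin S$.
\end{lemma}

\begin{proof}
For $n\in S$, use the standard basis of $\F_2^{\Omega_n}$. Suppose that $n\notin S$. Let $\Lambda$ act on $L^2(M)\otimes\ell^2(\Omega_n)$, by conjugation through $c_S$ on the first factor. By \eqref{indep}, every invariant vector is constant as a function on $\Omega_n$. For a Rademacher family, the unit vector $|\Omega_n|^{-1/2}\sum_\omega r_\omega\otimes\delta_\omega$ has squared distance $1-|\Omega_n|^{-1}\geq1/2$ from the constant functions. So \eqref{T} gives $\ell_n(c_S)^2\geq\kappa$.
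\end{proof}

We next express $\ell_n$ uniformly in $n$. Fix a first-order sentence, in a linear order and two ternary relations, whose finite models are the structures $(\{1,\ldots,n\},<,+,\cdot)$ and whose infinite models have $(\N,<,+,\cdot)$ as an initial segment. It suffices to require a least element, successors for nonmaximal elements, and the recursion equations for the partial operations. An \textbf{arithmetic code} on a frame consists of three relation codes on $\cB$, subject to the relation axioms and this sentence. Its \textbf{standard} elements are those with finitely many predecessors, and we identify them with integers.

Identify $\Omega_n$ with $\{1,\ldots,8^n-1\}$. The actions on these sets are uniformly computable. Hence there are formulae $\theta(n,t)$ and $\theta_i(n,t,j,k)$, with all other variables bounded by $t$, such that every $n$ has a $t$ satisfying $\theta(n,t)$, and for any such $t$ the formula $\theta_i(n,t,\cdot,\cdot)$ defines the graph of $s_i$ on $\Omega_n$. (Let $\theta$ say that $t$ bounds the codes of all the relevant computations.) Call $n\in\cB$ \textbf{visible} if there is a least $t=t_n\in\cB$ with $\theta(n,t)$. If $\cB$ is infinite, every standard $n$ is visible. Put
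\[
L(c,n)=\inf_{u\in U(M)}\max_i\sup_{b,b'\in\cB}\bigl(\|c_iubu^*c_i^*-ub'u^*\|_2-2\langle\theta_i(n,t_n,b,b')\rangle\bigr).
\]
This is a single formula in $c$, the element $n\in\cB$, and the codes. By Lemma \ref{pauli} and the conjugacy of Rademacher families,
\begin{equation}\label{L}
L(c,n)=\ell_n(c)+O(\delta)\qquad\text{for standard visible }n,
\end{equation}
provided that the axioms hold up to $\delta$. There is no error for a standard frame with an exact arithmetic code.

\subsection{A Tennenbaum argument}

For $j=0,1$, let $K_j$ be the set of $n$ such that the $n$th Turing machine outputs $j$ on input $n$. Recall that a degree is PA if and only if it computes a set separating $K_0$ from $K_1$.

\begin{thm}\label{tennenbaum}
The class of II$_1$ factors having a $\dd$-computable presentation for some non-PA degree $\dd$ has a finiteness test.
\end{thm}

\begin{proof}
Add to a frame an arithmetic code and two tuples $c^0,c^1$ of unitaries. Require, for every visible $n\in\cB$:
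\begin{itemize}
\item $\min(L(c^0,n),L(c^1,n))=0$;
\item for $j=0,1$, if $\cB$ satisfies the $\Sigma_1$ formula ``$n\in K_j$'', then $L(c^{1-j},n)\geq\kappa$.
\end{itemize}
For a standard frame with $|\cB|=l$, put $S_0=K_0\cap\{1,\ldots,l\}$ and $S_1=\{1,\ldots,l\}\setminus K_0$. The finite-dimensional algebras $L(G_{S_j})$ embed into $M$, and $c^j=c_{S_j}$ gives an exact solution by Lemma \ref{code}.

Suppose that the axioms hold up to $\delta$ with $\cB$ infinite. By \eqref{L}, for every $n\in\N$,
\[
\min_j\ell_n(c^j)<\kappa/4,\qquad\text{and}\qquad n\in K_j\ \Longrightarrow\ \ell_n(c^{1-j})>3\kappa/4.
\]
Fix tuples $\tilde c^j$ of rational points of the presentation with $\|\tilde c^j-c^j\|_2<\kappa/100$. This is a finite amount of information. By the usual perturbation of projections, one can compute from $n$ a tolerance with the following property: any $|\Omega_n|$ contractions in a II$_1$ factor that satisfy the Rademacher relations to this tolerance are termwise within $\kappa/100$ of a Rademacher family.

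On input $n$, use $\dd$ to search for $j\in\{0,1\}$ and rational points $(r_\omega)$ satisfying the relations to this tolerance, with
\[
\max_{i,\omega}\|\tilde c^j_ir_\omega(\tilde c^j_i)^*-r_{s_i\omega}\|_2<\kappa/2.
\]
Output the first $j$ found. The search terminates, and its output satisfies $\ell_n(c^j)<3\kappa/4$. So the output is $0$ on $K_0$ and $1$ on $K_1$, and $\dd$ is PA, a contradiction.
\end{proof}

Theorem \ref{A}(1) now follows from Proposition \ref{arith}.

\begin{rmk}\label{sharp}
The theory of II$_1$ factors is computably axiomatized. If $\dd$ is PA, it therefore computes a complete Henkin extension of this theory, and hence a II$_1$ factor whose presentation and theory are both $\dd$-computable. Thus Theorem \ref{A}(1) fails for every PA degree that does not already compute $\zo$.
\end{rmk}

\subsection{Examples}

\begin{cor}\label{exact}
If $M$ is a II$_1$ factor with a computable presentation, then $\Th(M)\equiv_T\zo$, and $\Th(M)$ is not $\forall_n$-axiomatizable for any $n$. This applies to $\R$, and to $L(\Gamma)$ for $\Gamma$ a countable ICC group with solvable word problem.
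\end{cor}

\begin{proof}
By \cite{CGM} (see \cite[Section 3]{GH}), $\Th(M)\leq_T\zo$ and the $\forall_n$-theory of $M$ is arithmetic for each $n$. A complete theory with an arithmetic set of axioms is arithmetic. So both assertions follow from Theorem \ref{A}(1).

To present $L(\Gamma)$, take as special points the unitaries $e^{ih}$ with $h\in\mathbb Q(i)\Gamma$ self-adjoint. By Kaplansky's density theorem they are dense in the unitary group, so they generate. Traces of their products are computable by power series. Finally, $\R=L(\Gamma)$ for $\Gamma$ the group of finitely supported permutations of $\N$.
\end{proof}

\begin{cor}
If $\Gamma$ is a finitely generated Powers group with solvable word problem, then $\Th(C^*_\lambda(\Gamma))\equiv_T\zo$.
\end{cor}

\begin{proof}
The upper bound is in \cite[Section 3]{GH}. Powers groups are ICC, and a self-adjoint $x\in\mathbb C\Gamma$ of trace zero has, for each $m$, an average of $m$ conjugates of norm at most $2\|x\|/\sqrt m$ \cite{dlH}. Hence, for positive contractions $x\in C^*_\lambda(\Gamma)$,
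\[
\tau(x)\leq\inf_{u_1,\ldots,u_m}\Bigl\|\frac1m\sum_iu_ixu_i^*\Bigr\|\leq\tau(x)+\frac2{\sqrt m}.
\]
So $\tau$ is an effective uniform limit of formulae. By Kaplansky's density theorem, $\Th(C^*_\lambda(\Gamma))$ computes $\Th(L(\Gamma))$.
\end{proof}

\section{Degrees of theories of existentially closed factors}

Recall that e.c. algebras, embeddable or not, are II$_1$ factors, and that their elementary substructures are again e.c. \cite{FGHS}.

\subsection{The general case}

\begin{thm}\label{ec}
The class of e.c. II$_1$ factors has a finiteness test.
\end{thm}

\begin{proof}
Add to a frame symmetries $a_1,\ldots,a_{18},h,d$ and a tuple $g$, with the following axioms:
\begin{enumerate}
\item $a_i\cZ a_i\subseteq\cZ$ for each $i$, and $h\in\cZ$;
\item every $x\in\cX$ satisfies $x=1$ or $\tau(dxdx)=0$;
\item for all unitaries $w,t_1,\ldots,t_{18}$,
\[
\|[w,d]\|_2\leq C\Bigl(\|[w,h]\|_2+\sum_i\|[w,a_it_i]\|_2+\sum_i\|[t_i,g]\|_2\Bigr).
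\]
\end{enumerate}
For a standard frame in $N=M_{2^l}(\mathbb C)$, take $a_i=s_i$, $h=Z_{e_1}$ and $g=g_N$. Let $d$ be the diagonal matrix $(-1)^{\omega_1\omega_2+\cdots+\omega_{l-1}\omega_l}$. For $u\neq0$ we have $dX_udX_u=\pm Z_v$ with $v\neq0$, so (2) holds. By Lemma \ref{gap}, each $t_i$ is within $O(\|[t_i,g]\|_2)$ of a unitary in $N'\cap M$. The first inequality of that lemma then gives (3) for a suitable $C$.

Now suppose that the axioms hold up to $\delta$ in an e.c. factor $M$, with $\cB$ infinite. Passing to an elementary substructure, we may assume that $M$ is separable. Then $\cZ$ and $\cX$ are countably infinite. We will violate (3) in an extension of $M$.

Exhaust $\cZ$ and $\cX$ by increasing finite subspaces $\cZ_k,\cX_k$ as in Lemma \ref{pauli}, and let $\rho_k$ send their elements to the nearby Pauli matrices. By (1), $a_i$ induces an involutive automorphism $\alpha_i$ of $\cZ$. Apply Lemma \ref{stable}(2) to $\rho_k$ and $\rho_k\circ\alpha_i$ on $\cZ_k\cap\alpha_i\cZ_k$, and pass to an ultrapower $M^{\mathcal U}$. We obtain representations $\rho$ of $\cZ$ and of $\cX$ in $M^{\mathcal U}$, uniformly within $O(\delta)$ of the inclusions, whose commutation signs are exactly the pairing. We also obtain unitaries $a_i'$ with
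\[
\|a_i'-a_i\|_2=O(\delta),\qquad a_i'\rho(z)a_i'^*=\rho(\alpha_iz)\quad(z\in\cZ).
\]

Put $A=\rho(\cZ)''$. We claim that $\|E_A(d)\|_2^2=O(\delta)$. The annihilator of $\cZ_k$ in $\cX$ is infinite. For any finite subspace $H$ of it, $\rho(\cZ_k)$ commutes with $\rho(H)$, so (2) gives
\[
\|E_{\rho(\cZ_k)''}(d)\|_2^2\leq\|E_{\rho(H)'}(d)\|_2^2=\E_{x\in H}\,\tau(d\rho(x)d\rho(x))\leq|H|^{-1}+O(\delta).
\]
Letting $|H|$ and then $k$ tend to infinity proves the claim.

Let $t_1,\ldots,t_{18}$ be the generators of a free group $F$, and put
\[
M_1=M^{\mathcal U}\mathbin{\bar\otimes}L(F),\qquad D=W^*(A,a_1't_1,\ldots,a_{18}'t_{18}).
\]
The $a'_i$ normalize $A$, so $D$ is densely spanned by the spaces $Aa'_\gamma\otimes t_\gamma$ for $\gamma\in F$. Hence $E_D(d)=E_A(d)$. Let $w$ be the generator of $L(\mathbb Z)$ in
\[
M_2=M_1*_D\bigl(D\mathbin{\bar\otimes}L(\mathbb Z)\bigr).
\]
By freeness, $\|[w,d]\|_2^2=2-2\|E_D(d)\|_2^2=2-O(\delta)$. On the other hand, $w$ commutes with $D$ and the $t_i$ commute with $M$, so the right side of (3) is $O(\delta)$. Since (3) is universal and $M$ is e.c., it holds up to $\delta$ in $M_2$. This is a contradiction for small $\delta$.
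\end{proof}

This proves Theorem \ref{A}(2). The finite forcing companion of the theory of II$_1$ factors is the theory of an e.c. factor and is computable from $\zo$ \cite[Sections 4 and 5]{GH}. So it has degree exactly $\zo$.

\subsection{One formula for all games}

The algebra $M_2$ above need not be embeddable, so the embeddable case requires a different test. A \textbf{game} consists of a finite set of questions, a rational distribution $\mu$ on pairs of questions, a finite set of answers, and a set of rejected answer pairs for each question pair. A \textbf{strategy} in a tracial algebra assigns to each question $q$ a partition of unity $(P^q_\alpha)$ indexed by the answers. It answers $(q,q')$ by $(\alpha,\beta)$ with probability $\tau(P^q_\alpha P^{q'}_\beta)$.

\begin{fact}[{\cite{MIP}; in this form, \cite[Theorem 1.1]{BCV}}]\label{mip}
From a Turing machine $e$ one can compute a game with the following properties. If $e$ halts, some finite-dimensional strategy is never rejected and satisfies $[P^q_\alpha,P^{q'}_\beta]=0$ whenever $\mu(q,q')>0$. If $e$ does not halt, every finite-dimensional strategy is rejected with probability at least $1/2$.
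\end{fact}

By lifting projections, the last assertion extends to strategies in embeddable algebras. We now move the dependence on $e$ into a parameter of fixed length.

\begin{lemma}\label{game}
There are $k\in\N$, a rational $\gamma>0$, and a formula $\loss(y,Y)$ which is a sum of squared $2$-norms of polynomials, with the following property. From $e$ one can compute a matrix algebra $N_e$ and a $k$-tuple $y_e$ of rational symmetries in $N_e$, containing $g_{N_e}$, such that:
\begin{enumerate}
\item if $e$ halts, then $\loss(y_e,Y)=0$ for some $l$ and some symmetry $Y\in N_e\otimes M_l(\mathbb C)$;
\item otherwise, $\loss(y_e,Y)\geq\gamma$ for every symmetry $Y$ in an embeddable II$_1$ factor containing $N_e$.
\end{enumerate}
\end{lemma}

\begin{proof}
Adding answers that are always rejected, assume that the answers are $1,\ldots,m$ with $3\mid m$. Choose a set $I$ whose size is a power of $8$, an involution $t$ of $I$ exchanging a subset $I^+$ with its complement, and a map $q$ from $I$ to the questions. Do this so that the law of $(q(i),q(ti))$, for uniform $i\in I^+$, is supported in the support of $\mu$ and is within $1/4$ of $\mu$ in total variation. For $i\in I^+$, let $r(i,\alpha)\in\F_2^m$ be the indicator of the set of $\beta$ such that $(\alpha,\beta)$ is rejected on $(q(i),q(ti))$. Put $r(i,\alpha)=0$ for $i\notin I^+$. Let $G\subseteq B(\ell^2I)$ be the group of signed permutation matrices preserving $q$.

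Let $N_0$ be the tensor product of $M_2(\mathbb C)$, a copy $\tilde Q$ of $M_{2^m}(\mathbb C)$, and a matrix algebra containing a diagonal partition of unity $(f_g)_{g\in G}$ with $\tau(f_g)\geq1/(2|G|)$. Apply Lemma \ref{select} to the list in $N_0$ consisting of $m$ copies of $1$, obtaining $N,Q,c$ and $x_1,\ldots,x_m$. In $N_e=N\otimes B(\ell^2I)$, consider the following symmetries:
\begin{itemize}
\item $u=\sum_gf_g\left(\begin{smallmatrix}0&g\\g^{-1}&0\end{smallmatrix}\right)$;
\item the control $W$, with respect to $Q$, of the family $\bigl(\sum_i\tilde X_{r(i,\alpha)}E_{ii}\bigr)_\alpha$;
\item the product $J$ of the permutation matrix $t$ and the flip of $Q\otimes\tilde Q$.
\end{itemize}
Here tildes mark the Pauli matrices of $\tilde Q$. Put $y_e=(c,u,W,J,g_{N_e})$ and
\[
\loss(y_e,Y)=\|S(Y,c)\|_2^2+\|[Y,u]\|_2^2+\|[YWYW,JYJ]\|_2^2.
\]

Let $M\supseteq N_e$ be a II$_1$ factor. A strategy in $P=N_e'\cap M$ gives a symmetry
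\begin{equation}\label{strategy}
Y=\sum_{i,\alpha}x_\alpha E_{ii}P^{q(i)}_\alpha,
\end{equation}
for which the first two terms vanish. By \eqref{control},
\[
YWYW=\sum_{i,\alpha}\tilde X_{r(i,\alpha)}E_{ii}P^{q(i)}_\alpha,\qquad JYJ=\sum_{i,\beta}\tilde Z_{e_\beta}E_{ii}P^{q(ti)}_\beta.
\]
Let $P_{i,r}$ be the sum of the $P^{q(i)}_\alpha$ with $r(i,\alpha)=r$. By orthonormality of the Pauli matrices, the third term equals
\[
\E_{i\in I}\sum_{r,\beta}\bigl\|P_{i,r}P_\beta^{q(ti)}-(-1)^{r_\beta}P_\beta^{q(ti)}P_{i,r}\bigr\|_2^2.
\]
This vanishes for the perfect strategy of Fact \ref{mip}, which proves (1). For projections $p,p'$ we have $\|pp'+p'p\|_2^2\geq2\tau(pp')$. So the third term is always at least the rejection probability for questions sampled from $I^+$. In the situation of (2), it is therefore at least $1/4$.

It remains to see that any symmetry $Y$ with $\loss(y_e,Y)\leq\e^2$ is within $O(\e)$ of one of the form \eqref{strategy}. By Lemma \ref{select}(2), we may assume that $Y$ commutes with $N_0$. Then
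\[
\|[Y,u]\|_2^2=\sum_g\tau(f_g)\|[Y,g]\|_2^2\geq\dist(Y,G'\cap M)^2,
\]
so we may assume that $Y\in G'\cap M$. This algebra is a direct sum of copies of $N\otimes P$, one for each question in the range of $q$. Apply Lemma \ref{select}(2) in each summand and average the squared errors.
\end{proof}

\subsection{The embeddable case}

Put $\Loss(y)=\inf_Y\loss(y,Y)$. If $y$ lies in a matrix algebra $N$, then $\Loss(y)$ is the same in all embeddable II$_1$ factors containing $N$. Indeed, any such factor contains $N\otimes\R$ and embeds over $N$ into an ultrapower of it.

\begin{thm}\label{emb}
The class of e.c. embeddable factors has a finiteness test.
\end{thm}

\begin{proof}
Add to a frame a tuple $c$ of symmetries, of the shape used in Lemma \ref{select} for $k$-tuples. Let $g$ be its subtuple in the position of $g_Q$. For a $k$-tuple $y$ of symmetries, put
\begin{align*}
\out(y)&=\sum_i\sup_{v\in U(M)}\Bigl(\|[v,y_i]\|_2-2\sup_{z\in\cZ,\,x\in\cX}\|[v,zx]\|_2\Bigr),\\
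\chi(y,x,c)&=\|S(x,c)\|_2+\|y-T(x,c)\|_2+\|[x,y]\|_2+\|[g,y]\|_2,\\
\Psi(x,Y,c)&=\loss(T(x,c),Y)+C_1\bigl(\|S(x,c)\|_2+\|[Y,x]\|_2+\|[Y,g]\|_2\bigr).
\end{align*}
We choose large constants $C_1,C_2$, then a small rational $\eta>0$, and finally $\delta$ much smaller than $\eta$. The axioms are:
\begin{enumerate}
\item $\Psi(x,Y,c)\geq\gamma/2$ for all symmetries $x,Y$;
\item for every $y$: $\out(y)\geq\eta$, or $\Loss(y)\leq3\gamma/4$, or there are a unitary $u$ and a symmetry $x$ with $\chi(uyu^*,x,c)\leq C_2\eta$.
\end{enumerate}
Informally, $c$ lists the tuples of large loss in the algebra of the frame, and the correctness of the list is a universal statement.

Consider a standard frame in a matrix algebra $N_*$. Take a finite $\eta$-net of the $k$-tuples of symmetries in $N_*$ and keep the points with $\Loss\geq\gamma/2$. Add one $y_e$ with $e$ nonhalting, so that the list is nonempty. Conjugate the entries into pairwise commuting matrix algebras. The resulting list $(y^j)$ is admissible; let $c$ be given by Lemma \ref{select}.

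If $\out(y)<\eta$, then $\sum_i\dist(y_i,N_*)<\eta$, so $y$ is within $3\eta$ of a net point. If also $\Loss(y)>3\gamma/4$, that point was kept. Since $\chi(y^j,x_j,c)=0$, axiom (2) holds for suitable $C_2$.

For (1), we may move $x$ and $Y$ by a constant multiple of the quantity multiplying $C_1$. So we may assume that $x=\sum_jx_jp_j$ is a mixture and that $Y$ commutes with $Q$. Then $\|[Y,x]\|_2^2=2\|Y-\sum_jp_jYp_j\|_2^2$, so we may also assume that $Y$ commutes with every $p_j$. Now
\[
\loss(T(x,c),Y)=\sum_j\tau(p_j)\loss^{p_jMp_j}(y^jp_j,Yp_j)\geq\gamma/2,
\]
because the nonzero corners are embeddable II$_1$ factors. Thus (1) holds for suitable $C_1$.

Now suppose that the axioms hold up to $\delta$ in an e.c. embeddable factor $M$, with $\cB$ infinite. No embeddable extension of $M$ contains $x,Y$ with $\Psi(x,Y,c)\leq\gamma/4$. Apply compactness to the diagram of $M$. We get a quantifier-free formula $\varphi$ and a tuple $z$ in $M$ with $\varphi(c,z)<1$ such that, in every embeddable algebra,
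\begin{equation}\label{certificate}
\varphi(c',z')<1\quad\Longrightarrow\quad\Psi(x,Y,c')>\gamma/4\ \text{ for all }x,Y.
\end{equation}
View each $N_e$ inside $\R$. Let $\mathcal E$ be the set of machines $e$ for which there are $c',z',x$ in $\R$ with
\[
\varphi(c',z')<1\qquad\text{and}\qquad\chi(y_e,x,c')<2C_2\eta.
\]
A search through matrices over $\mathbb Q(i)$ shows that $\mathcal E$ is computably enumerable. We reach a contradiction by showing that it is the set of nonhalting machines.

Suppose that $e$ does not halt. Since $\cZ$ is infinite, Lemma \ref{pauli} provides arbitrarily large matrix algebras $N\subseteq M$ whose Pauli matrices are within $O(\delta)$ of $\cZ\cX$. Place a copy $y$ of $y_e$ in one of them. As $\dist(v,N'\cap M)\leq\max_{a,b}\|[v,Z_aX_b]\|_2$, we have $\out(y)=O(\delta)$. Also $\Loss(y)\geq\gamma$. So (2) gives $u,x$ with $\chi(uyu^*,x,c)<2C_2\eta$. Embed $M$ into an ultrapower of $\R$ so that $uyu^*$ goes to $y_e$. By \L o\'s's theorem, $e\in\mathcal E$.

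Suppose instead that $e$ halts and that $c',z',x$ witness $e\in\mathcal E$. Since $y_e$ contains $g_{N_e}$, Lemma \ref{gap} shows that $x$ and the subtuple $g'$ of $c'$ are within $O(\eta)$ of $P=N_e'\cap\R$. Take $l$ as in Lemma \ref{game}(1). As $P\cong\R$, there is a copy of $M_l(\mathbb C)$ in $P$ whose commutant in $P$ is still within $O(\eta)$ of $x$ and $g'$. Choose $Y\in N_e\otimes M_l(\mathbb C)$ with $\loss(y_e,Y)=0$. Then $\Psi(x,Y,c')=O(\eta)$, which contradicts \eqref{certificate} for small $\eta$.
\end{proof}

This completes the proof of Theorem \ref{A}.

\section{Infinitely generic algebras}

\subsection{The upper bound}

Each class in Theorem \ref{B} is inductive, has an arithmetic set of axioms, and has the joint embedding property. We use the following standard properties of infinite forcing; see \cite{HW} and, for continuous logic, \cite[Section 5]{FGHS}.

\begin{fact}\label{generic}
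In each of these classes, every algebra embeds into an infinitely generic one, which can be taken separable if the given algebra is. Infinitely generic algebras are e.c., inclusions between them are elementary, and they all have the same theory $T^\infty$.
\end{fact}

\begin{lemma}\label{upper}
$T^\infty$ is computable from true second-order arithmetic.
\end{lemma}

\begin{proof}
The value in $T^\infty$ of a prenex sentence $\sup_{x_1}\inf_{x_2}\cdots\psi$ equals
\[
\sup_{(A_1,a_1)}\inf_{(A_2,a_2)}\cdots\psi(a_1,a_2,\ldots),
\]
where $A_1\subseteq A_2\subseteq\cdots$ range over separable algebras of the class and $a_i$ is a tuple in $A_i$. Indeed, by Fact \ref{generic}, either player of this game can pass at each turn to an infinitely generic extension and make a nearly optimal choice there. Separable algebras and embeddings are coded by reals. So comparing this value with a rational is a second-order statement, uniformly in the sentence.
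\end{proof}

\subsection{II$_1$ factors}

\begin{thm}\label{second}
For tracial von Neumann algebras, and for embeddable tracial von Neumann algebras, $T^\infty$ computes true second-order arithmetic.
\end{thm}

\begin{proof}
The algebras $L(G_S)$ are embeddable, since the $G_S$ are residually finite. So in either class there is an infinitely generic $M$ containing all of them. By Theorem \ref{ec} or \ref{emb}, Proposition \ref{arith} interprets $(\N,+,\cdot)$ in $M$, with $\delta$ as small as we wish. By Lemma \ref{translate}, it suffices to find a formula coding all sets.

Let $L^*(a,c)$ be the infimum of $L(c,n)$ over solutions $a'$ of the finiteness test, arithmetic codes on $\cB_{a'}$, and visible $n\in\cB_{a'}$ whose initial segment has $|a|$ elements. The last condition is expressed by a rounded bijection formula, as in Proposition \ref{arith}. We impose all these requirements by penalties which vanish on exact solutions and exceed $3$ unless the requirements hold up to $\delta$. Every integer is visible in a large enough standard frame. So \eqref{L} gives
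\[
L^*(a,c)=\ell_{|a|}(c)+O(\delta)\qquad\text{whenever }\nu(a)<1.
\]
Round $L^*$ to be $0$ below $\kappa/3$ and $1$ above $2\kappa/3$. By Lemma \ref{code}, the parameter $c_S$ then codes $S$.
\end{proof}

\subsection{\cstar-algebras}

Fix an infinitely generic \cstar-algebra $A$ containing a copy of every separable unital \cstar-algebra. In this subsection, tuples consist of self-adjoint contractions. The direct sum of any nonempty family of tuples of a given length generates a separable \cstar-algebra, so we may regard it as a tuple in $A$. For tuples of equal length, put
\[
\Delta(y,c)=\inf_{v^*v=1}\max_i\|v^*c_iv-y_i\|.
\]
Composing isometries shows that $\Delta(y,c)\leq\Delta(y,z)+\Delta(z,c)$.

\begin{lemma}\label{Delta}
If $c\mapsto y$ extends to a unital $*$-homomorphism, then $\Delta(y,c)=0$. Moreover, $\Delta(\bigoplus_jy^j,c)\leq\sup_j\Delta(y^j,c)$.
\end{lemma}

\begin{proof}
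We claim that $\Delta(y,c)\leq\max_i\|\Phi(c_i)-\pi(y_i)\|$ whenever $\pi:C^*(1,y)\to B(H)$ is a faithful representation and $\Phi:C^*(1,c)\to B(H)$ is unital completely positive (u.c.p.). The first assertion follows at once. The second follows by taking $\Phi$ to be a direct sum of compressions.

Let $A_0\preceq A$ be separable and contain $y$ and $c$. Represent it faithfully, with infinite multiplicity, on a separable Hilbert space $H_0$. By Arveson's theorem, $\pi^{-1}$ extends to a u.c.p. map $\Phi':B(H)\to B(H_0)$. By Voiculescu's theorem \cite[Section 1.7]{BO}, $\Phi'\circ\Phi$ is a point-norm limit of compressions by isometries in $B(H_0)$. Since $A_0$ is e.c., the claim follows.
\end{proof}

Let $\pi_n$ be the representation of $\Lambda$ on the functions of mean zero on $\Omega_n$. These representations are real, irreducible and pairwise inequivalent. Write $\mathbf s_n=(\pi_n(s_i))_{i\leq18}$. For an $18$-tuple $y$, put
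\[
P_n(y)=\max\spec\Bigl(\frac1{18}\sum_iy_i\otimes\pi_n(s_i)\Bigr).
\]
By Schur's lemma and the choice of $\kappa$, we have $P_n(\mathbf s_n)=1$ and $P_n(\mathbf s_l)\leq1-\kappa$ for $l\neq n$. Also
\begin{equation}\label{Lip}
P_n(y)\leq P_n(c)+\Delta(y,c).
\end{equation}

\begin{lemma}\label{H}
For each $k$ there is a formula $H(y^1,\ldots,y^k;b)$ such that, for every nonempty $E\subseteq\N^k$, some $b_E$ in $A$ satisfies
\[
H(y^1,\ldots,y^k;b_E)=\max\Bigl(0,\ \sup_{\bar n\in E}\frac1k\sum_jP_{n_j}(y^j)\Bigr).
\]
\end{lemma}

\begin{proof}
For $z=(z^1,\ldots,z^k)$, let $\Theta_{\bar n}(z)=\frac1{18k}\sum_{i,j}z^j_i\otimes\pi_{n_j}(s_i)$, where $\pi_{n_j}$ acts on the $j$th of $k$ tensor factors. Put $h(z)=\max(0,\sup_{\bar n\in E}\max\spec\Theta_{\bar n}(z))$. Let $b_E=(b_0,b')$ be a copy in $A$ of the universal tuple of self-adjoint contractions with $\Theta_{\bar n}(b')\leq b_0\otimes1$ for all $\bar n\in E$. Then
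\[
h(z)=\inf_{z_0}\bigl(\|z_0\|+2\Delta((z_0,z),b_E)\bigr).
\]
Indeed, compressing the defining inequalities gives $\leq$, and the scalar $z_0=h(z)$ gives equality by Lemma \ref{Delta}. Using this formula for $h$, let
\[
H=\sup_z\bigl(h(z)-\max_j\Delta(z^j,y^j)\bigr).
\]
We have $\max\spec\Theta_{\bar n}(z)\leq\frac1k\sum_jP_{n_j}(z^j)$, so \eqref{Lip} gives the required upper bound on $H$. It is attained when the $z^j$ are the canonical copies of the $y^j$ in a copy of the minimal tensor product of the algebras $C^*(1,y^j)$.
\end{proof}

\begin{thm}\label{cstar}
For unital \cstar-algebras, $T^\infty$ computes true second-order arithmetic.
\end{thm}

\begin{proof}
We first interpret $(\N,+,\cdot)$ with the parameter $p_0=(b_{\N},b_{\neq},b_=,b_+,b_\times)$. Put $\e=\kappa/20$ and
\[
\Dom(y)=\e^{-1}\max\bigl(0,\ 1-H(y;b_\N),\ H(y,y;b_{\neq})-1+\kappa/2\bigr).
\]
Then $\Dom(\mathbf s_n)=0$. If $\Dom(y)<1$, there is a unique $n=|y|$ with $P_n(y)>1-\e$, and $P_l(y)<1-\kappa+3\e$ for all $l\neq n$. Let $E$ be equality, or the graph of addition or multiplication. On $\{\Dom<1\}$, the value $H(\cdot\,;b_E)$ exceeds $1-\e$ if the corresponding integers satisfy $E$, and is below $1-2\e$ otherwise. Rounding gives formulae $\Eq,\operatorname{Add},\operatorname{Mul}$. They have the following properties, with $y,y'$ ranging over $\{\Dom<1\}$.
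\begin{enumerate}
\item The three formulae are $\{0,1\}$-valued, and $\Eq$ defines an equivalence relation respected by the other two.
\item The set $\{\Dom=0\}$ is nonempty and meets every equivalence class.
\item For every $y$ there is $c$ such that $\Delta(y,c)\geq\kappa/2$, and $\Delta(y',c)=0$ for all $y'$ inequivalent to $y$.
\end{enumerate}
For (3), let $c$ be the direct sum of all these $y'$. Then $P_{|y|}(c)\leq1-\kappa+3\e$, so $\Delta(y,c)\geq\kappa-4\e$ by \eqref{Lip}.

We now eliminate the parameter. Regard all these formulae as depending on an arbitrary tuple $p$ in place of $p_0$. Let $\Adm(p)$ be the axiom expressing (1)--(3), where each universal quantifier over the domain is written $\sup_y(\cdots-2\max(0,2\Dom(y)-1))$. Then $\Adm(p_0)=0$.

Fix a sufficiently small rational $\eta>0$ and suppose that $\Adm(p)<\eta$. Then (1)--(3) hold up to $\eta$ on $\mathcal Y=\{\Dom<1/2\}$. Let $\nu$ be $\Dom$ rounded linearly between $1/4$ and $1/2$, and round $\Eq,\operatorname{Add},\operatorname{Mul}$ once more. By (1) and (2), the resulting formulae interpret a structure $\mathfrak N_p$ whose elements are the equivalence classes in $\mathcal Y$.

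We claim that $\Delta(y,c)$, rounded between $\kappa/8$ and $\kappa/4$, codes all subsets of $\mathfrak N_p$, provided that we allow one extra coordinate in $c$ as a flag for the empty set. Let $S\subseteq\mathcal Y$ be a nonempty union of classes and put $c_S=\bigoplus_{y'\in S}y'$. By Lemma \ref{Delta}, $\Delta(y,c_S)=0$ for $y\in S$. For $y\in\mathcal Y\setminus S$, take $c$ as in (3). Lemma \ref{Delta} gives $\Delta(c_S,c)\leq\eta$, whence
\[
\Delta(y,c_S)\geq\Delta(y,c)-\Delta(c_S,c)\geq\kappa/2-2\eta>\kappa/4.
\]
This proves the claim.

Let $\theta_0$ be the monadic second-order sentence characterizing $(\N,+,\cdot)$ up to isomorphism. For any monadic second-order sentence $\theta$, Lemma \ref{translate} shows that
\[
\inf_p\min\bigl(1,\ \sigma_{\theta_0\wedge\theta}(p)+\Adm(p)/\eta\bigr)
\]
has value $0$ in $A$ if $(\N,+,\cdot)\models\theta$, and value $1$ otherwise.
\end{proof}

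\begin{proof}[Proof of Theorem \ref{B}]
The degree of $T^\infty$ is given by Lemma \ref{upper} and Theorems \ref{second} and \ref{cstar}. In particular, $T^\infty$ is not hyperarithmetic. By the continuous version of Simpson's theorem \cite[Section 5]{GH}, if an arithmetic universal theory has an e.c. model whose theory is not hyperarithmetic, then its e.c. models have continuum many theories.
\end{proof}

Theorem \ref{cstar} relies on universal \cstar-algebras, which are not available as parameters in $\mathcal O_2$. Our results do not determine the degrees of the theories of $\mathcal O_2$, of full group \cstar-algebras, or of $C(\mathbb P)$, all of which appear in \cite{GH}. In particular, we leave open the following \cstar-analogue of Theorem \ref{A}.

\begin{question}
Does $\Th(\mathcal O_2)$ compute first-order arithmetic? Does the theory of every e.c. \cstar-algebra?
\end{question}

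\end{document}
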